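# FAMILIES OF MORSE FUNCTIONS WITHOUT BIRTHS AND DEATHS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an $h$-principle for families of Morse functions on connected manifolds of dimension at least two. Once enough cancelling pairs have been inserted, a family of 1-forms with Morse zeros can be deformed into a family of differentials without creating or cancelling any zero. As an application, we determine which bundles $p\colon M\to B$ with closed connected fibres of dimension at least $2\dim B+2$ carry a fibre-wise Morse function. The answer is given by the Becker-Gottlieb transfer, and it depends only on the underlying fibration.

2020 *Mathematics Subject Classification.* Primary 57R45, 57R70; Secondary 55R12, 57Q10, 58J52.

Higher torsion invariants of a fibre bundle $p\colon M\to B$ are computed from a function on $M$ that has only simple singularities along the fibres. The best case is that of a fibre-wise Morse function, whose critical points form a finite covering of $B$. In this paper, we study when such a function exists. We begin with the history of the question.

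A generic one-parameter family of functions contains birth-death points. Their analysis underlies the work of Cerf ([Ce]) and of Hatcher and Wagoner ([HW]) on pseudo-isotopies. Igusa showed in [I1] and [I2] that no worse singularities are needed if the fibres have larger dimension than the base, and he based his construction of higher Franz-Reidemeister torsion on this fact ([I3]). Eliashberg and Mishachev removed the restriction on the dimension in [EM2] and [EM3]. Vassiliev proved a general homological $h$-principle for avoiding singularities of codimension at least two in the space of functions ([V], see also [K]). Birth-death points have codimension one, so they lie outside the scope of these results. For Morse functions, the $h$-principle already fails without parameters because of the Morse inequalities, see [CL].

On the analytic side, Bismut and Goette computed the torsion forms of Bismut and Lott ([BL]) for bundles with a fibre-wise Morse function and a fibre-wise Smale gradient field ([BG]). Goette removed the transversality condition in [G1], and compared the result with Igusa's torsion in [G2]. His formula holds for every flat coefficient bundle, but it requires a function that is Morse on every fibre. Puchol and Yan have since studied the analysis near birth-death points in [PY]. Fibre-wise Morse functions have been constructed by hand on particular bundles, for instance in [G1], Section 5, and in [BW]. To our knowledge, no general existence theorem was available.

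We show that births and deaths can be avoided whenever this is formally possible and there is room for a supply of extra critical points. Let the base and the fibres of $p$ be closed and connected, of dimensions $k$ and $n$. A *Morse form* is a vertical 1-form $\alpha$ whose derivative at each zero is symmetric and non-degenerate. A *reservoir* for $\alpha$ is a fibre-wise embedded disc bundle $[0,1]\times D(\eta)$ over a finite covering of $B$, near which $\alpha$ is the differential of the first coordinate. Here, $\eta$ is a vector bundle that has subbundles of all ranks, for example a trivial one. Let $\alpha_N$ be obtained from $\alpha$ by inserting $N$ cancelling pairs of each index into the reservoir. The precise definitions are given in Section 1.

**0.1. Theorem.** *Let $n\ge2$, and let $\alpha$ be a Morse form with a reservoir. For all sufficiently large $N$, the form $\alpha_N$ is homotopic through Morse forms with fixed zero set to the vertical differential of a fibre-wise Morse function.*

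There is no restriction on $\dim B$. We prove a relative version in Theorem 1.8, which has the following consequence for a single compact connected manifold $X$. Fix a box $D=[0,1]\times D^{n-1}$ in the interior of $X$, and put $D_N=[0,2^{-N}]\times D^{n-1}$. Fix a function $h_0$ near $\partial X\cup D$ that has no critical points and equals the first coordinate near $D$. Let $\mathcal M_N(X)$ and $\mathcal F_N(X)$ be the spaces of Morse functions and of Morse forms that agree with $h_0$ and $dh_0$, respectively, near $\partial X\cup D_N$. We regard them as simplicial sets of smooth families. Inserting one pair of each index into $D_N\setminus D_{N+1}$ gives maps from the $N$-th spaces to the $(N+1)$-st.

**0.2. Corollary.** *If $\dim X\ge2$, then the differential induces a weak homotopy equivalence*
$$\operatorname{hocolim}_N\mathcal M_N(X)\;\longrightarrow\;\operatorname{hocolim}_N\mathcal F_N(X)\;.$$

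The right hand side involves only configurations of points and sections of a sphere bundle over their complements.

For fibres of large dimension, Theorem 0.1 gives a complete solution of the existence problem. Let $t(p)$ be the fibre-wise Becker-Gottlieb transfer of $p$. A finite covering $C\to B$, a lift $C\to M$ and a vector bundle over $C$ define a twisted transfer in the same group as $t(p)$. We call such classes *elementary*, see Definition 4.1. A *multisection* is a non-empty submanifold of $M$ that projects onto $B$ as a finite covering.

**0.3. Theorem.** *Let $k\ge1$ and $n\ge2k+2$. The following are equivalent.*

1. *The bundle $p$ carries a fibre-wise Morse function.*
2. *The bundle $p$ carries a Morse form with at least one zero.*
3. *The bundle $p$ has a multisection, and $t(p)$ is elementary.*

*In particular, (1) depends only on the fibre homotopy type of $p$.*

Thus in this range, no invariant of the smooth structure can obstruct a fibre-wise Morse function, and higher torsion is no exception. Every fibre homotopically trivial bundle has such a function, and so does every bundle that is homeomorphic to a bundle with one. Theorem 0.1 of [G1] therefore applies to all of them. The condition on $t(p)$ is a real restriction: in Example 4.3, we exhibit bundles over $S^4$ that have sections and fibres of arbitrarily large dimension, but no fibre-wise Morse function. However, this obstruction disappears after a base change of degree one.

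**0.4. Theorem.** *Let $k\ge1$ and $n\ge2k+2$, and let $B$ be oriented. The following are equivalent.*

1. *There is a closed oriented $k$-manifold $B'$ and a map $B'\to B$ of nonzero degree such that the pull-back of $p$ carries a fibre-wise Morse function.*
2. *The map $p_*\colon H_k(M;\mathbb Q)\to H_k(B;\mathbb Q)$ is surjective.*

*Condition (2) holds if the fibres have nonzero Euler characteristic. If $p$ has a section, then $B'\to B$ can be chosen of degree one.*

Consequently, for fibres with nonzero Euler characteristic, an identity between real characteristic classes of degree at most $\frac n2-1$ holds for all bundles once it holds for those with a fibre-wise Morse function.

Our main tool is the wrinkling theorem of Eliashberg and Mishachev ([EM1]). It produces a function whose additional critical points come in pairs, each of which lives over a disc in $B$ and dies at its boundary. We keep each pair alive as a tiny cancelling pair and lead it to the reservoir. For one parameter, this is the classical device of moving births to the beginning of a path ([Ce], [HW]). In general, the travelling pairs would collide with each other and with the remaining wrinkles. We avoid this by subdividing the wrinkles, in a variant of the chopping of [EM1], and by moving the pairs in an order given by a colouring of the base. The closest earlier result that we know is Eliashberg's theorem on maps with prescribed folds ([E]). It concerns targets of dimension at least two, and it does not make the folds transversal to the fibres of a given projection.

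We do not obtain a bound for $N$, and we do not claim that the range $n\ge2k+2$ is optimal. Our functions need not admit Smale gradient fields, which are obstructed in general by [BG] and [G1], Remark 5.14.

The paper has four sections. Section 1 describes the insertion of cancelling pairs and states the relative theorem. In Section 2, we apply the wrinkling theorem and subdivide the wrinkles. In Section 3, we move the pairs and finish the proof of the $h$-principle. Section 4 contains the proofs of Theorems 0.3 and 0.4, and applications to disc bundles and $h$-cobordisms.

## 1. Morse forms and cancelling pairs

We introduce Morse forms in Section 1.a. In Section 1.b, we explain how to insert a cancelling pair along a multisection, and we show that this operation respects homotopies. The relative version of Theorem 0.1 is stated in Section 1.c.

**1.a. Morse forms.** In Sections 1–3, the base $B$ is a compact connected $k$-manifold. The fibres of $p\colon M\to B$ are compact connected manifolds of dimension $n\ge2$. Both may have boundary. We write $\partial^vM$ for the union of the boundaries of the fibres, $TX$ for the vertical tangent bundle, and $d^X$ for the vertical differential. Multisections are required to avoid $\partial^vM$. A vertical form is called *exact* if it is of the form $d^Xh$.

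**1.1. Definition.** A *Morse form* is a smooth section $\alpha$ of $T^*X$ that has no zeros on $\partial^vM$, and whose vertical derivative at each zero is a non-degenerate symmetric bilinear form. A *homotopy* of Morse forms is a Morse form on $M\times[0,1]\to B\times[0,1]$.

The zero set of a Morse form is empty or a multisection, and it moves by an isotopy during a homotopy. A positive multiple of a Morse form, that is, its product with a positive function, is again a Morse form.

**1.b. The insertion of a pair.** Let $0\le s\le n-1$. Write the points of $\mathbb R^n$ as $(z,x)$ with $z\in\mathbb R$ and $x=(x^-,x^+)\in\mathbb R^s\times\mathbb R^{n-1-s}$, and put
$$Q(x)=-|x^-|^2+|x^+|^2\;,\qquad \ell(z,x)=z+Q(x)\;.$$
Fix a compactly supported function $\theta\colon\mathbb R\to\mathbb R$ such that $1+\theta'$ is negative at $0$ and has exactly two zeros, both simple. Fix a compactly supported radial function $\psi\colon\mathbb R^{n-1}\to[0,1]$ that equals $1$ near $0$ and satisfies
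$$\sup|\theta|\cdot|d\psi(x)|<2|x|=|dQ(x)|\qquad\text{for }x\ne0\;.\tag{1.2}$$
Any cut-off function has this property after a sufficiently large dilation. The *standard pair* of index $s$ is the function
$$P(z,x)=z+Q(x)+\psi(x)\,\theta(z)\;.\tag{1.3}$$
By (1.2), it has no critical points off the axis $x=0$. On the axis, it has two non-degenerate critical points, of indices $s$ and $s+1$.

Put $E=\{|\ell|\le a,\ |x|\le a\}$, where $a$ is so large that $P-\ell$ is supported in the interior of $E$ and $P(E)\subset[-a,a]$. The box $E$ and the functions $\ell$ and $P$ are invariant under $O(s)\times O(n-1-s)$. For $0<r\le1$, the rescaling $(z,x)\mapsto(r^2z,rx)$ maps $E$ into itself and multiplies $\ell$ by $r^2$.

**1.4. Definition.** A *marking* of a Morse form $\alpha$ is a multisection $\sigma$ on which $\alpha$ does not vanish, together with a splitting $\ker\alpha|_\sigma=\eta^-\oplus\eta^+$ into Euclidean vector bundles. Its *index* is the rank of $\eta^-$, which may differ between the components of $\sigma$.

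Let $E_\sigma\to\sigma$ be the associated bundle of boxes. A *chart* is a fibre-wise embedding $e\colon E_\sigma\to M\setminus\partial^vM$ with the following properties. It restricts to the inclusion of $\sigma$, its derivative along $\eta^-\oplus\eta^+$ is a positive multiple of the identity, and $e^*\alpha=\mu\,d\ell$ for a positive function $\mu$. We let $\alpha\#e$ be the Morse form that equals $\mu\,dP$ in the chart and $\alpha$ elsewhere.

Suppose that $\alpha=d^Xg$ on the chart. The level sets of $\ell$ in $E$ are connected, so $g\circ e=\lambda\circ\ell$ for a family of functions $\lambda$ with $\lambda'>0$. We let $g\#e$ be equal to $\lambda\circ P$ in the chart and to $g$ elsewhere. Then $d^X(g\#e)$ is a positive multiple of $\alpha\#e$. The two are equal if the functions $\lambda$ are affine.

We also consider charts that are defined only over a part of $\sigma$. We then require that each box meets $\sigma$ only in its centre.

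**1.5. Lemma.** *Let $\sigma$ be a marking of $\alpha$, and let $e_0$ be a chart over a neighbourhood of a closed subset $\sigma_0\subset\sigma$.*

1. *If $\alpha$ is exact near $\sigma\setminus\sigma_0$, then there is a chart $e$ over $\sigma$ that agrees with $e_0$ near $\sigma_0$. Each box of $e$ either lies in the corresponding box of $e_0$, or is smaller than any size prescribed in advance.*
2. *In general, the same holds after a homotopy of $\alpha$. This homotopy creates no zeros, is supported in an arbitrarily small neighbourhood of a compact subset of $\sigma\setminus\sigma_0$, and does not change $\alpha|_\sigma$.*

*Proof.* Near $\sigma$, choose a function $L$ and a map $x$ to $\eta^-\oplus\eta^+$, both vanishing on $\sigma$. We require that along $\sigma$, the form $d^XL$ is a positive multiple of $\alpha$, and $d^Xx|_{\ker\alpha}$ is a positive multiple of the identity. These conditions are convex. Using a partition of unity on $\sigma$, we may therefore assume that near $\sigma_0$, the functions $L$ and $x$ are the coordinates $\ell$ and $x$ of $e_0$.

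In case (1), we can arrange in the same way that $d^XL$ is a positive multiple of $\alpha$ on a whole neighbourhood of $\sigma$. In case (2), we achieve this by changing $\alpha$. Away from $\sigma_0$, we interpolate linearly between $\alpha$ and a multiple of $d^XL$ that agrees with $\alpha$ along $\sigma$. If the interpolation takes place sufficiently close to $\sigma$, then no zeros appear.

Now $(L-Q(x),x)$ are fibre-wise coordinates near $\sigma$. Compose their inverse with the rescaling by a function $r\colon\sigma\to(0,1]$. We take $r=1$ near $\sigma_0$, and we take $r$ small wherever the coordinates are not those of $e_0$. This gives the chart $e$. $\square$

**1.6. Lemma.** *Let $(\alpha_t,\sigma_t)_{t\in[0,1]}$ be a homotopy of Morse forms with markings, and let $e_0$ and $e_1$ be charts for $t=0$ and $t=1$. Then $\alpha_0\#e_0$ and $\alpha_1\#e_1$ are homotopic.*

*If all data are independent of $t$ over a neighbourhood of a closed set $B_0\subset B$, then the homotopy can be chosen stationary near $p^{-1}(B_0)$. At the same time, it can be chosen stationary near a closed set $K\subset M$, provided that $\alpha_t$ is stationary near $K$ and that $K$ is disjoint from all $\sigma_t$ and from both charts.*

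*Proof.* Make the homotopy constant near $t=0$ and $t=1$. Apply Lemma 1.5 (2) to the bundle $M\times[0,1]\to B\times[0,1]$, keeping the given charts over $B\times\{0,1\}\cup B_0\times[0,1]$. Then insert the standard pairs. $\square$

**1.c. The relative $h$-principle.** We now fix a place in which to store cancelling pairs.

**1.7. Definition.** Let $R\to B$ be a non-empty finite covering. Let $\eta\to R$ be a Euclidean vector bundle of rank $n-1$ that has a subbundle of each rank. A *reservoir* for $\alpha$ is a fibre-wise embedding of a neighbourhood of
$$\mathcal R=[0,1]\times D(\eta)\subset\mathbb R\times\eta$$
into $M\setminus\partial^vM$, on which $\alpha=dz$ for the first coordinate $z$. We put $\mathcal R_N=[0,2^{-N}]\times D(\eta)$.

For each $s$, choose a splitting $\eta=\eta^-\oplus\eta^+$ with $\operatorname{rk}\eta^-=s$. For $\nu\ge1$, choose distinct numbers $z_{\nu,s}\in(2^{-\nu},2^{1-\nu})$. Then $\rho_{\nu,s}=\{z_{\nu,s}\}\times R$ is a marking of index $s$. For suitable small $r=r_\nu$, the maps
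$$(z',x')\longmapsto\big(z_{\nu,s}+r^2\ell(z',x'),\,rx'\big)$$
are disjoint charts in the interior of $\mathcal R_{\nu-1}\setminus\mathcal R_\nu$. We call them the *standard charts*. Let $\alpha_N$ be obtained by inserting pairs in all standard charts with $\nu\le N$. Where $\alpha=d^Xh$, we define $h_N$ in the same way, so that $\alpha_N=d^Xh_N$.

**1.8. Theorem.** *Let $\alpha$ be a Morse form with a reservoir $\mathcal R$, and let $B_0\subset B$ be a closed set that contains $\partial B$. Put*
$$A_N=p^{-1}(B_0)\cup\partial^vM\cup\mathcal R_N\;,$$
*and assume that $\alpha=d^Xh$ near $A_0$. Then for all sufficiently large $N$, there is a fibre-wise Morse function $h'$ that agrees with $h_N$ near $A_N$, and a homotopy of Morse forms from $\alpha_N$ to $d^Xh'$ that is stationary near $A_N$. The zero set can be kept fixed during the homotopy.*

The proof occupies Sections 2 and 3. The last sentence of the theorem follows from the others. Indeed, the isotopy of the zero set extends to a fibre-wise ambient isotopy that is the identity near $A_N$, and we can pull back both the homotopy and $h'$ along it.

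*Proof* of Theorem 0.1 and Corollary 0.2. Theorem 0.1 is the case $B_0=\emptyset$ with closed fibres. For the corollary, take a family in $\mathcal F_\nu(X)$ over $D^k$ that comes from a family in $\mathcal M_\nu(X)$ near $\partial D^k$. Apply Theorem 1.8 to $D^k\times X\to D^k$, with $B_0=\partial D^k$ and with $D_\nu$ as reservoir. It shows that after stabilisation, the family deforms into $\mathcal M_{\nu+N}(X)$ relative to $\partial D^k$. Hence all relative homotopy groups vanish in the colimit. $\square$

## 2. Wrinkles and their subdivision

In Section 2.a, we use the wrinkling theorem to replace $\alpha$ by a function $g$ that has additional singularities of a standard type. In Section 2.b, we concentrate these singularities near finitely many sections, each of which is defined over a small ball in $B$.

**2.a. The wrinkling theorem.** We recall the notion of a fibred wrinkle from [EM1] in the case of real valued functions.

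**2.1. Definition.** A *wrinkle* of index $s$ of a function $g\colon M\to\mathbb R$ is an open set $W\subset M$ with coordinates $(u,z,x)\in W'\times W''$ of the following kind. The $u$ are coordinates on $B$, the set $W'\subset\mathbb R^k\times\mathbb R$ is an open ball about $0$ of radius greater than one, and $W''\subset\mathbb R^{n-1}$ is an open ball about $0$. On $W$, we require that
$$g=\lambda_u\big(f_u(z)+Q(x)\big)\qquad\text{with}\qquad f_u(z)=z^3+3\big(|u|^2-1\big)z\;,\tag{2.2}$$
where $\lambda_u$ is a smooth family of increasing diffeomorphisms of $\mathbb R$. The set $\{x=0\}$ is the *axis* of $W$.

In [EM1], the functions $\lambda_u$ are only defined locally, and they may be decreasing. They can be extended after shrinking $W$, and a decreasing family can be made increasing by replacing $z$ by $-z$ and $s$ by $n-1-s$.

The derivative $\partial_zf$ is positive outside the unit ball of $W'$. Choose a function $\kappa\ge0$ with compact support in $W'$ such that
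$$\gamma=\partial_zf+\kappa>0\qquad\text{on }W'\;.$$
Choose a cut-off function $\psi_0$ with compact support in $W''$ that equals $1$ near $0$. The *regularised differential* of $g$ is given on each wrinkle by
$$\beta=d^Xg+\lambda_u'\big(f_u(z)+Q(x)\big)\,\psi_0(x)\,\kappa(u,z)\,dz\;,\tag{2.3}$$
and by $d^Xg$ elsewhere. It has no zeros on the wrinkles.

**2.4. Theorem** ([EM1], Theorem 1.5B, for the target $B\times\mathbb R$). *Let $\alpha$ be a nowhere vanishing vertical 1-form on a compact fibre bundle. Suppose that $\alpha=d^Xh$ near a closed set $A$ that contains the boundary of the total space. Then there is a function $g$ that agrees with $h$ near $A$, and whose fibre-wise critical points lie in finitely many disjoint wrinkles away from $A$. The regularised differential of $g$ is homotopic to $\alpha$ through nowhere vanishing forms, by a homotopy that is stationary near $A$.*

Assume now that we are in the situation of Theorem 1.8, and let $C$ be the zero set of $\alpha$. The derivative of $\alpha$ along $C$ is symmetric. So there is a function $h_C$ near $C$ whose vertical differential agrees with $\alpha$ to first order along $C$. Using a partition of unity on $B$, we may take $h_C=h$ over a neighbourhood of $B_0$. The difference $d^Xh_C-\alpha$ vanishes to second order along $C$. Hence a linear interpolation close to $C$ is a homotopy of Morse forms, after which $\alpha=d^Xh_C$ near $C$.

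We apply Theorem 2.4 to the complement of a small tubular neighbourhood of $C$. This gives a function $g$ on $M$ with the following properties.

1. It agrees with $h$ near $A_0$, and with $h_C$ near $C$.
2. Its fibre-wise critical points outside $C$ lie in finitely many disjoint wrinkles, which are disjoint from $A_0\cup C$.
3. Its regularised differential $\beta$ is a Morse form with zero set $C$. It is homotopic to $\alpha$ by a homotopy that is stationary near $A_0$.

The following notion will keep track of zeros inside a wrinkle.

**2.5. Definition.** Write a vertical form on a part of a wrinkle as $a\,dz+b$, where $b$ contains only the differentials of $x$. It is *tame* if $\langle b,dQ\rangle>0$ for $x\ne0$.

Tame forms make up a convex set. The component $b$ of a tame form vanishes on the axis by continuity. Therefore the zeros of a tame form are exactly the zeros of $a$ on the axis. Both $d^Xg$ and $\beta$ are tame.

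**2.b. Concentrating the singularities.** Fix a Riemannian metric on $B$, and let $\varepsilon>0$ be small. The supports of the functions $\kappa$ project to a compact subset of $B\setminus B_0$. We cover this subset by the interiors of finitely many smooth closed balls $V\subset B\setminus B_0$ of diameter at most $\varepsilon$. We assign to each ball a *colour* in $\{0,\dots,k\}$, such that distinct balls of the same colour are disjoint. For example, we can take slightly thickened handles of a fine triangulation, coloured by their index. In each $V$, choose an open set $U$ whose closure lies in the interior of $V$, such that the sets $U$ still form a cover.

Multiply each $\kappa$ by a partition of unity subordinate to the sets $U$, and by a partition of unity in $z$ subordinate to open intervals of length $\varepsilon$. Enumerate the nonzero products for all wrinkles together as $\kappa_1,\dots,\kappa_m$. Each $\kappa_j$ belongs to one wrinkle, of index $s_j$ say. It is supported in $U_j\times J_j$, where $J_j$ is an open interval of length $\varepsilon$ and $U_j\subset V_j$ is one of the pairs of sets above. The same ball may occur for several $j$. We choose the enumeration such that the colour $c(j)$ of $V_j$ is non-decreasing in $j$.

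Let $V_j^+$ be the closed $(k+1)\varepsilon$-neighbourhood of $V_j$. For small $\varepsilon$, the set $V_j^+\times\overline{J_j}$ lies in the ball $W'$ of the corresponding wrinkle. Choose pairwise distinct numbers $z_j\in J_j$, and put
$$y_j(u)=(u,z_j,0)\quad\text{for }u\in V_j^+\;,\qquad m_j(u)=\int\kappa_j(u,z)\,dz\;.\tag{2.6}$$
The sections $y_j$ are pairwise disjoint, and $m_j\ge0$ has compact support in $U_j$.

Let $\delta_j\ge0$ be a function of $z$ with compact support in $J_j$ and with integral one. Let $\psi_j$ be a cut-off function in $x$ that equals $1$ near $0$ and is supported where $\psi_0=1$. These functions will be specified in Section 3.b. On each wrinkle, we sum over the indices $j$ that belong to it, and define
$$\Phi(u,z)=\sum_j\int_{-\infty}^z\big(\kappa_j(u,t)-m_j(u)\,\delta_j(t)\big)\,dt\;,\tag{2.7}$$
$$g_1=\lambda_u\big(f_u+\psi_0\Phi+Q\big)\;,\qquad \beta_1=d^Xg_1+\Lambda\sum_j\psi_j\,m_j\,\delta_j\,dz\;,\tag{2.8}$$
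where $\Lambda=\lambda_u'(f_u+\psi_0\Phi+Q)>0$. Outside the wrinkles, we put $g_1=g$ and $\beta_1=\beta$.

**2.9. Proposition.** *If $\varepsilon$ is sufficiently small, then the following holds for all choices of $\delta_j$ and $\psi_j$.*

1. *The function $g_1$ is smooth. On each wrinkle, $d^Xg_1$ is tame, and its $dz$-component on the axis is $\Lambda\cdot(\gamma-\sum_jm_j\delta_j)$.*
2. *The form $\beta_1$ is a Morse form with zero set $C$. It is tame on each wrinkle, and it is homotopic to $\beta$ by a homotopy supported in the wrinkles.*

*Proof.* The $j$-th summand of $\Phi$ is supported in $U_j\times J_j$, and its absolute value is at most $m_j(u)$. In particular, $\psi_0\Phi$ has compact support in the wrinkle, so $g_1$ is smooth. If $z\in J_j$, then $J_j\subset[z-\varepsilon,z+\varepsilon]$. Therefore
$$|\Phi(u,z)|\le\sum_{j\colon z\in J_j}m_j(u)\le\int_{z-\varepsilon}^{z+\varepsilon}\kappa(u,t)\,dt\le2\varepsilon\max\kappa\;.$$
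The $x$-component of $d^Xg_1$ is $\Lambda\cdot(dQ+\Phi\,d\psi_0)$, and $d\psi_0$ vanishes near the axis. So $d^Xg_1$ is tame for small $\varepsilon$. The formula on the axis follows from $\sum_j\kappa_j=\kappa$. This proves (1).

The form $\beta_1$ has the same $x$-component as $d^Xg_1$, and it equals $\Lambda\gamma\,dz$ on the axis. Thus $\beta$ and $\beta_1$ are both tame, with positive $dz$-component on the axis. The linear homotopy between them has no zeros on the wrinkles, which proves (2). $\square$

We fix such an $\varepsilon$ from now on.

## 3. Extending the pairs over the whole base

The new critical points of $g_1$ lie close to the partial sections $y_j$. In Section 3.a, we extend these to disjoint multisections over all of $B$. In Section 3.b, we insert cancelling pairs along these multisections and prove Theorem 1.8.

**3.a. Extending partial sections.** General position would suffice for the following result if $k$ were small compared with $n$. The colouring allows us to dispense with any such assumption.

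**3.1. Proposition.** *Let $Y\to B$ be a smooth fibre bundle whose fibres are connected manifolds without boundary of dimension at least two. Let $U_j\subset V_j\subset V_j^+$ and $c(j)$ be as in Section 2.b. Let $y_j$ be a section of $Y$ over $V_j^+$, and let $\rho_j\subset Y$ be a multisection, for $1\le j\le m$. Assume that these $2m$ subsets of $Y$ are pairwise disjoint.*

*Then there is an isotopy through pairwise disjoint multisections from $\rho_1,\dots,\rho_m$ to $\sigma_1,\dots,\sigma_m$, such that $\sigma_j$ contains $y_j$ over a neighbourhood of $\overline{U_j}$. It consists of $m$ successive steps. The $j$-th step moves one sheet of $\rho_j|_{V_j}$ by the formula*
$$(u,t)\longmapsto a_j\big(u,t\,\varphi_j(u)\big)\;.$$
*Here, $a_j\colon V_j\times[0,1]\to Y$ is a homotopy of sections from that sheet to $y_j$, and $\varphi_j$ is a cut-off function that is supported in the interior of $V_j$ and equals $1$ near $\overline{U_j}$.*

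*Proof.* Say that $i$ is *close to* $j$ if
$$\operatorname{dist}(V_i,V_j)\le\big(k-c(j)\big)\,\varepsilon\;.$$
In this case $V_j\subset V_i^+$, so $y_i$ is defined over all of $V_j$. Note that $j$ is close to itself.

We construct the $a_j$ by induction. Choose one sheet of $\rho_j$ over the ball $V_j$. We require $a_j$ to avoid the following *obstacles* over $V_j$:

1. the current positions of all other sheets of all $m$ multisections;
2. the sections $y_i$ for all $i>j$ that are close to $j$.

Suppose that the first $j-1$ steps have been carried out in this way, and let $i\ge j$ be close to $j$. We claim that over $V_j$, the section $y_i$ is disjoint from the current positions of all sheets. For a point that has not been moved, this holds by assumption. So consider a point that was moved in a step $l<j$. It lies over $V_l\cap V_j$, so this intersection is not empty.

If $c(l)=c(j)$, then $V_l=V_j$, so $i$ is close to $l$. Otherwise $c(l)<c(j)$, and
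$$\operatorname{dist}(V_i,V_l)\le\operatorname{dist}(V_i,V_j)+\varepsilon\le\big(k-c(l)\big)\,\varepsilon\;,$$
so again $i$ is close to $l$. Since $i>l$, the section $y_i$ was an obstacle in step $l$. This proves the claim.

It follows that the obstacles for step $j$ are finitely many pairwise disjoint sections over $V_j$. They are disjoint both from the chosen sheet and from $y_j$. By the isotopy extension theorem, their complement in $Y|_{V_j}$ is a fibre bundle over $V_j$. Its fibres are connected, because they are obtained by removing finitely many points from a connected manifold of dimension at least two. Since $V_j$ is contractible, any two sections of this bundle are smoothly homotopic. This gives $a_j$. $\square$

**3.b. A proof of Theorem 1.8.** We keep the notation of Section 2, and we let $N\ge m$. Let $\rho$ be the union of the markings $\rho_{\nu,s}$ with $\nu\le N$. For $1\le j\le m$, put $\rho_j=\rho_{j,s_j}$. The index of $\rho_j$ is thus that of the wrinkle containing $y_j$.

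*Step 1. The positions of the pairs.* Let $Y$ be obtained from $M$ by removing $\partial^vM$, $C$, $\mathcal R_N$, and those $\rho_{\nu,s}$ with $\nu\le N$ that are not among the $\rho_j$. This is a bundle with connected fibres. Proposition 3.1 gives an isotopy from $\rho$ to a multisection $\sigma$, during which the removed markings stay fixed. The isotopy avoids $C\cup\mathcal R_N$, and it is stationary over a neighbourhood of $B_0$.

Choose a compact neighbourhood $U_j^*\subset V_j$ of $\overline{U_j}$ over which $\sigma$ contains $y_j$. For small $\varepsilon'>0$, put
$$\Delta_j=\big\{\,(u,z,x)\bigm|u\in U_j^*,\ |z-z_j|\le\varepsilon',\ |x|\le\varepsilon'\,\big\}\;.$$
We take $\varepsilon'$ so small that the intervals $[z_j-\varepsilon',z_j+\varepsilon']$ are disjoint and lie in $J_j$, that $\psi_0=1$ on $\Delta_j$, and that $\Delta_j$ meets $\sigma$ only in $y_j$.

*Step 2. The choice of $\delta_j$ and $\psi_j$.* Choose $\psi_j$ with support in $\{|x|<\varepsilon'\}$, and equal to $1$ for $|x|\le\varepsilon'/2$. Since $\gamma>0$, we can use
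$$\zeta_j(u,z)=\int_{z_j}^z\gamma(u,t)\,dt$$
in place of $z$ as a coordinate on $\Delta_j$. For small $r>0$, define a family $e_j$ of embeddings of $E$ over $U_j^*$ by
$$(\zeta_j,x)=(r^2z',rx')\qquad\text{for }(z',x')\in E\;.$$
We take $r$ so small that the image lies in $\Delta_j\cap\{|x|<\varepsilon'/2\}$. Because $1+\theta'(0)<0$, we can now choose $\delta_j$ with support so close to $z_j$ that
$$1+\theta'\big(\zeta_j(u,z)/r^2\big)<0\qquad\text{for }u\in U_j^*\text{ and }z\in\operatorname{supp}\delta_j\;.\tag{3.2}$$

This completes the definition of $g_1$ and $\beta_1$. They have the following properties.

- We have $\beta_1=d^Xg_1$ outside the disjoint compact sets $\Delta_j^0=\Delta_j|_{\operatorname{supp}m_j}$.
- On the image of $e_j$, we have $\beta_1=\Lambda\,d^X(\zeta_j+Q)$ by (2.8). So $e_j$ is a chart for $\beta_1$.
- By Proposition 2.9 (1), every fibre-wise critical point of $g_1$ outside $C$ lies in the image of some $e_j$ over $\operatorname{supp}m_j$.

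*Step 3. The markings and charts.* The form $\beta_1$ has no zeros on $Y$. Consider the bundle $a_j^*\ker\beta_1$ over $V_j\times[0,1]$. Over $V_j\times\{0\}$, it has the splitting of index $s_j$ that comes from the reservoir. Over $V_j\times\{1\}$, it has the splitting of index $s_j$ that comes from the coordinates $(x^-,x^+)$. The space of splittings of a given index is connected, and $V_j$ is contractible. Hence these two splittings extend over $V_j\times[0,1]$. In this way, the isotopy from $\rho$ to $\sigma$ becomes a homotopy of markings of $\beta_1$.

Over a neighbourhood of $B_0$, we have the standard charts of the reservoir. Along $y_j$ over $U_j^*$, we have the charts $e_j$. The form $\beta_1$ is exact near the remaining part of $\sigma$. By Lemma 1.5 (1), there is a chart $e$ for $(\beta_1,\sigma)$ that agrees with the standard charts near $B_0$, and with $e_j$ along $y_j$ near $\overline{U_j}$. We choose it such that it avoids $C\cup\mathcal R_N$, and such that its only boxes meeting $\Delta_j^0$ are those of $e_j$.

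*Step 4. The Morse function.* Outside the image of $e$, we put $h'=g_1$. On the boxes that do not meet any $\Delta_j^0$, we put $h'=g_1\#e$. On the boxes of $e_j$ over a neighbourhood of $\overline{U_j}$, we put
$$h'=\lambda_u\Big(f_u(z)+\Phi(u,z)+Q(x)+r^2\,\psi(x/r)\,\theta\big(\zeta_j/r^2\big)\Big)\;.\tag{3.3}$$
If $m_j(u)=0$, then $f_u+\Phi-\zeta_j$ depends only on $u$ on the box, so (3.3) equals $g_1\#e_j$ there. Hence the definitions agree on overlaps, and $h'$ is smooth. It equals $h_N$ near $A_N$.

We compare $d^Xh'$ with the Morse form $\beta_1\#e$. Outside the sets $\Delta_j^0$, they are positive multiples of each other. On $\Delta_j^0$, both are tame by (1.2). On the axis of $\Delta_j^0$, their $dz$-components are positive multiples of
$$\gamma\cdot\big(1+\theta'(\zeta_j/r^2)\big)-m_j\,\delta_j\qquad\text{and}\qquad\gamma\cdot\big(1+\theta'(\zeta_j/r^2)\big)\;,$$
respectively. We have $m_j\delta_j\ge0$, and by (3.2), this term is supported where the second expression is negative. So the two expressions have the same sign everywhere, and they coincide near their two zeros.

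Therefore $d^Xh'$ and $\beta_1\#e$ have the same zeros, and they are positive multiples of each other near these zeros. In particular, $h'$ is a fibre-wise Morse function. Moreover, the linear homotopy from $d^Xh'$ to $\beta_1\#e$ consists of Morse forms, and it is stationary near $A_N$.

*Step 5. The homotopy.* Section 2.a, Proposition 2.9 (2) and Step 3 give homotopies of Morse forms with markings
$$(\alpha,\rho)\;\simeq\;(\beta,\rho)\;\simeq\;(\beta_1,\rho)\;\simeq\;(\beta_1,\sigma)\;.$$
They are stationary over a neighbourhood of $B_0$. The forms are also stationary near $\partial^vM\cup\mathcal R_N$, and the markings avoid this set. By Lemma 1.6, the form $\alpha_N$ is homotopic to $\beta_1\#e$ by a homotopy that is stationary near $A_N$. Together with Step 4, this proves Theorem 1.8. $\square$

## 4. The existence of fibre-wise Morse functions

Theorem 1.8 reduces the existence of a fibre-wise Morse function to a question about vector fields. We recall the relevant facts on transfers in Section 4.a, and we prove Theorems 0.3 and 0.4 in Sections 4.b and 4.c. Section 4.d treats bundles with boundary. Throughout this section, $B$ is closed.

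**4.a. Transfers and Euler classes.** For a bundle $M\to B$ with compact fibres $X_b$, let $\omega_B(M)$ be the group of homotopy classes of sections of the bundle with fibres $\Omega^\infty\Sigma^\infty X_{b+}$. This group is covariant for maps over $B$. We use the following standard facts, for which we refer to [BeG1], [BeG2] and Part II of [CJ].

**(a)** The fibre-wise transfer is an element $t(p)\in\omega_B(M)$. It is compatible with base change, and it is preserved by fibre homotopy equivalences.

**(b)** By fibre-wise Atiyah duality, $\omega_B(M)$ is the group of stable homotopy classes of sections of the sphere bundle $S^{TX}$ that equal $\infty$ on $\partial^vM$. Hence a vertical vector field $v$ without zeros on $\partial^vM$ has a stable Euler class $\operatorname{eu}(M,v)\in\omega_B(M)$. This class is additive when $M$ is cut along a bundle of hypersurfaces on which $v$ has no zeros. It equals $t(p)$ if $v$ points outward along $\partial^vM$, in particular if the fibres are closed.

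**(c)** Suppose that $\dim M<2(n-1)$, that is, $n\ge k+3$. Then $\operatorname{eu}(M,v)=0$ if and only if $v|_{\partial^vM}$ extends to a vertical vector field without zeros.

For a finite covering $C\to B$, the group $\omega_B(C)$ is the stable cohomotopy group $\omega^0(C)$.

**4.1. Definition.** Let $C\to B$ be a finite covering, let $c\colon C\to M$ be a map over $B$, and let $\eta\to C$ be a real vector bundle. The map $-1\colon S^\eta\to S^\eta$ defines an element of $\omega^0(C)$. Its image under $c_*$ is denoted by $t(C,c,\eta)\in\omega_B(M)$. Classes of this form are called *elementary*.

Disjoint union corresponds to addition, and we have $t(C,c,\eta\oplus\mathbb R)=-t(C,c,\eta)$. So the elementary classes form a subgroup, which is preserved by fibre homotopy equivalences.

Now let the fibres be closed, let $c\colon C\hookrightarrow M$ be a multisection, and let $TX|_C=\eta\oplus\eta^\perp$. Let $M'$ be the complement of an open tubular neighbourhood of $C$. Suppose that on the closure of this neighbourhood, $v$ is the linear vector field given by $-1$ on $\eta$ and by $+1$ on $\eta^\perp$. Then (b) gives the Poincaré-Hopf formula
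$$t(p)=t(C,c,\eta)+\iota_*\operatorname{eu}(M',v)\;,\tag{4.2}$$
where $\iota\colon M'\to M$ is the inclusion.

**4.b. A proof of Theorem 0.3.** Assume (1). The critical set $C$ is a multisection. Near $C$, the gradient field can be deformed into the linear field above without creating zeros, with $\eta$ the negative eigenbundle of the Hessian. Since there are no zeros on $M'$, (4.2) implies (3).

Assume (3), and write $t(p)=t(C,c,\eta)$. We can arrange that $C\ne\emptyset$ by adding two copies of the given multisection, equipped with the trivial bundles of ranks $0$ and $1$. Because $n>k$, we can deform $c$ over $B$ into an embedding. Adding or removing a trivial summand $\mathbb R^2$ does not change $t(C,c,\eta)$, and every bundle of rank at least $k+2$ over $C$ has such a summand. So we may assume that $\eta$ has rank $k$ or $k+1$ on each component. Then $n-\operatorname{rk}\eta\ge k$, so $\eta$ embeds into $TX|_C$.

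Choose a vector field $v$ that is linear near $C$ as above. By (4.2), we have $\iota_*\operatorname{eu}(M',v)=0$. On each fibre, $M$ is obtained from $M'$ by attaching $n$-cells. Since $n\ge k+2$, the map $\iota_*$ is injective, so $\operatorname{eu}(M',v)=0$. We also have $n\ge2k+2\ge k+3$, so by (c) we can choose $v$ without zeros on $M'$. The dual of $v$ with respect to a vertical metric that is Euclidean near $C$ is a Morse form with zero set $C$. This proves (2).

Assume (2), and let $\alpha$ have zero set $C\ne\emptyset$. As $n>k$, the bundle $TX|_C$ has a nowhere vanishing section. Pushing $C$ slightly in its direction gives a multisection $R$ on which $\alpha$ does not vanish. The bundle $\eta=\ker\alpha|_R$ has a trivial summand of rank $n-1-k$, which is at least half its rank. Trivial subbundles and their complements therefore provide subbundles of all ranks.

By Lemma 1.5 (2), we may assume that $\alpha$ has a chart along $R$. In the coordinates $(\ell,x)$ of this chart, $\alpha$ is a positive multiple of $d\ell$. After rescaling the coordinates and multiplying $\alpha$ by a positive function, we obtain a reservoir. Now Theorem 0.1 implies (1).

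Finally, in this range of dimensions, $p$ has a multisection if and only if some non-empty finite covering of $B$ lifts to $M$. Together with (a), this shows that (3) depends only on the fibre homotopy type. $\square$

The condition on the transfer cannot be omitted.

*4.3. Example.* Let $V\to S^4$ be the sum of a trivial complex line and a complex plane bundle whose second Chern class is a generator $u$. The projective bundle $M=\mathbb P(V)\to S^4$ has fibre $\mathbb CP^2$, and it has a section. Let $x\in H^2(M)$ be the hyperplane class. Then $x^3+ux=0$ and $e(TX)=3x^2+u$. With the orientation for which $\int_Mux^2=1$, we obtain
$$\int_Me(TX)\,x^2=-2\;.$$
If there were a fibre-wise Morse function, then the Poincaré-Hopf theorem would express this number as a signed sum of integrals of $x^2$ over the components of the critical set. These components would be copies of $S^4$, on which $x$ vanishes. So there is no such function.

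The same argument applies to $M\times S^{2l}\to S^4$ for all $l\ge1$, where the integral is $-4$. On the other hand, $M\times S^{2l+1}\to S^4$ has a section and a nowhere vanishing vertical vector field. For $l\ge3$, it therefore has a fibre-wise Morse function by Theorem 0.3.

**4.c. A proof of Theorem 0.4.** Assume (1), and pass to a component of $B'$ that has nonzero degree. The critical set is a finite covering of this component. It maps to $M$, and its fundamental class maps to a nonzero multiple of $[B]$. This proves (2). If the fibres have Euler characteristic $\chi\ne0$, then (2) follows from the transfer, whose composite with $p_*$ is multiplication by $\chi$.

Assume (2). By Thom's theorem, there is a closed connected oriented $k$-manifold with a map to $M$ whose composite with $p$ has nonzero degree. The pull-back of $p$ to this manifold has a section. So it remains to treat the case in which $p$ has a section $\sigma$, and to find a base change of degree one.

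For a connected pointed space $X$, the theorem of Barratt, Priddy, Quillen and Segal provides a natural acyclic map
$$\operatorname{hocolim}_m\,(X^m)_{h\Sigma_m}\;\longrightarrow\;\Omega^\infty_0\Sigma^\infty X_+\;,\tag{4.4}$$
see [BP], [MS] and [RW]. The colimit is formed by adding the base point, and the map sends $m$ points to their sum minus $m$ times the base point. We apply (4.4) to the fibres of $p$, with base points given by $\sigma$.

Let $[\sigma]=t(B,\sigma,0)$. The class $t(p)-\chi\,[\sigma]$ is represented by a section of the bundle formed by the targets of (4.4). Taking the homotopy pull-back of (4.4) along this section gives a map $B^\sharp\to B$ with acyclic homotopy fibres. Such a map induces an isomorphism in oriented bordism. Hence there is a closed oriented $k$-manifold $B'$ with a map to $B^\sharp$ such that $B'\to B$ has degree one.

Let $p'\colon M'\to B'$ be the pull-back of $p$. Since $B'$ is compact, its map to the homotopy colimit can be taken to land in some finite stage $m$. It thus defines an $m$-sheeted covering $C\to B'$ and a lift $c\colon C\to M'$ such that
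$$t(C,c,0)-m\,[\sigma]=t(p')-\chi\,[\sigma]\qquad\in\omega_{B'}(M')\;.$$
So $t(p')$ is elementary. By Theorem 0.3, the bundle $p'$ has a fibre-wise Morse function over each component of $B'$. $\square$

**4.d. Disc bundles and $h$-cobordisms.** If a part of the vertical boundary is trivialised, then its collar contains a reservoir, and the restriction $n\ge2k+2$ can be weakened or dropped. We call a fibre-wise Morse function *constant in type* if its critical set is a trivial covering of $B$, and if the positive and negative eigenbundles of its Hessian are trivial. Such a function is in particular framed in the sense of [I2], and it has no birth-death points.

**4.5. Corollary.** *Let $B$ be a closed connected $k$-manifold.*

1. *Let $M\to B$ be a bundle with fibre $D^n$, where $n\ge2$ and $k$ is arbitrary. Suppose that it is trivialised near $\partial^vM$, and that the resulting framing of $TX$ near $\partial^vM$ extends over $M$. Then the first coordinate function near $\partial^vM$ extends to a fibre-wise Morse function that is constant in type.*
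2. *Let $M\to B$ be a bundle of $n$-dimensional $h$-cobordisms on a fixed closed connected manifold, where $n\ge k+3$. Then there is a fibre-wise Morse function that is constant in type, attains its minimum exactly on the bottom boundary, and attains its maximum exactly on the top boundary.*

*Proof.* In case (1), let $\alpha$ be the first element of the dual framing. It has no zeros, and the collar of $\partial^vM$ contains a trivial reservoir. The zeros of $\alpha_N$ form a trivial covering with trivial eigenbundles, and this property is preserved under homotopy. So the claim follows from Theorem 1.8.

In case (2), let $\partial_0M$ be the bottom boundary. Let $v$ point inward along $\partial_0M$ and outward along the top boundary. By additivity, $\operatorname{eu}(M,v)$ is the difference of $t(p)$ and the image of the transfer of $\partial_0M\to B$. This difference vanishes by (a), because $\partial_0M\to M$ is a fibre homotopy equivalence. By (c), there is a nowhere vanishing vertical 1-form that equals the differential of the collar coordinate near both ends. The bottom collar contains a trivial reservoir, so we can conclude as in case (1). Finally, we make the function sufficiently steep on thin collars to obtain the required extreme values. $\square$
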